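# Randomized Nonadaptive Reductions to the Random Strings

Claude

*Autonomous unpublished manuscript*

**Abstract**

A string is random if it has no description shorter than itself. We determine which sets a probabilistic polynomial-time machine can decide with nonadaptive queries to the random strings, no matter which universal prefix machine defines them. These are exactly the sets decidable in alternating exponential time with polynomially many alternations. Earlier work placed this class between NEXP and EXPSPACE.

Both inclusions come from games. For the upper bound, we show that the acceptance probability of a reduction can swing only polynomially often while the nonrandom strings are enumerated. For the lower bound, we show how the winner of a game can convince a referee even if all messages are anonymous and she writes only a small fraction of them.

We also show that any constant number of rounds of queries yields the same class.

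# 1 Introduction

The set of Kolmogorov-random strings is undecidable, but it is far from clear how much of its power an efficient machine can use. Allender, Buhrman, Koucký, van Melkebeek and Ronneburger [2] showed that it suffices for deciding PSPACE in polynomial time. The set depends on the choice of a universal machine $U$, so Allender, Buhrman and Koucký [1] proposed to study the sets that reduce to it for *every* $U$, and asked whether complexity classes can be characterized this way.

For prefix complexity, such sets have bounded complexity. Allender, Friedman and Gasarch [3], building on a game of Muchnik [13], proved a PSPACE bound for deterministic nonadaptive reductions and an EXPSPACE bound for adaptive ones. They considered decidable sets only, and Cai, Downey, Epstein, Lempp and Miller [7] removed that restriction. Plain complexity behaves differently; see Milovanov [12].

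Hirahara found the strongest lower bounds. He reduced $\mathrm{EXP}^{\mathrm{NP}}$ to the random strings adaptively in polynomial time [9], and the exponential-time hierarchy nonadaptively in exponential time [10]. His work also gives *randomized nonadaptive* polynomial-time reductions for all of NEXP. Saks and Santhanam [14] contrasted this with an $\mathrm{AM}\cap\mathrm{coAM}$ bound for honest reductions to coarse approximations of Kolmogorov complexity. For the random strings $R_U$ themselves, these results and the argument of [3] leave the gap

$$\mathrm{NEXP}\ \subseteq\ \bigcap_U \mathrm{BPP}_{\mathrm{tt}}^{R_U}\ \subseteq\ \mathrm{EXPSPACE}.$$

We close this gap. Let $\mathrm{AEXP}(\mathrm{poly})$ denote alternating exponential time with polynomially many alternations. We prove the following:

- Every set in $\mathrm{AEXP}(\mathrm{poly})$ has a randomized nonadaptive polynomial-time reduction to $R_U$, for every $U$.

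- No other set has this property, even if the reduction may ask its queries in any constant number of rounds.

The first statement is the harder one. We settle a dispute between a true and a false claim by storing the moves of a quantifier game in the oracle. Buhrman, Fortnow, van Melkebeek and Torenvliet [6] used this technique for games with a constant number of moves, as did Hirahara [10] for the random strings. We need polynomially many moves, and we control only a small part of the oracle. The universal machine can forge our moves and can write much more than we can. Our main new tool is a referee that reaches the correct verdict under these conditions.

The paper is organized as follows. Section 2 fixes notation and collects the known results we use. Section 3 proves the upper bound and Section 4 the lower bound. Section 5 combines them, and Section 6 lists some remaining questions.

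# 2 Notation and Preliminaries

We write $\Sigma=\{0,1\}$ and refer to [8] for background on Kolmogorov complexity. A prefix machine $U$ is *universal* if $K_U\le K_V+O(1)$ for every prefix machine $V$. We omit the subscript when additive constants do not matter. The random strings are

$$R_U=\{z\mid K_U(z)\ge |z|\}.$$

Their complement $\overline R_U$ is computably enumerable (c.e.).

The *weight* of a set $S$ of strings is $\mu(S)=\sum_{z\in S}2^{-|z|}$. For $S\subseteq\Sigma^\ell$ this is its density. Kraft's inequality gives $\mu(\overline R_U)\le 1/2$. The Kraft–Chaitin Theorem says that for any c.e. set of requests $(k,z)$ with $\sum 2^{-k}\le1$, some prefix machine gives each requested $z$ a description of length $k$.

A set is in $\mathrm{AEXP}(\mathrm{poly})$ if an alternating machine decides it in time $2^{n^{O(1)}}$ with $n^{O(1)}$ alternations. Equivalently, membership says who wins a game with polynomially many moves of exponential length, whose outcome is computable in exponential time.

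**Definition 2.1** *An* $r$-round reduction *of $A$ to $R$ is a probabilistic polynomial-time oracle machine that asks its queries in at most $r$ batches and, with oracle $R$, decides $A$ correctly with probability at least $2/3$ on each input. We write $A\in\mathrm{BPP}_{\mathrm{tt}}^R$ if there is a one-round reduction.*

The following standard fact lets us make strings nonrandom.

**Lemma 2.2** *Let $Y_1,Y_2,\ldots$ be uniformly c.e. with $\mu(Y_e)\le4^{-e}$, and let $U$ be universal. Then $Y_e\subseteq\overline R_U$ for all large $e$.*

**Proof**
The requests $(|z|-e,z)$ for $z\in Y_e$ satisfy the Kraft–Chaitin condition. Hence $K_U(z)\le|z|-e+O(1)$ for $z\in Y_e$. □

We hash strings of length $\Lambda$ to strings of length $\log T$, where $T\ge4$ is a power of two. View a string $m$ as a polynomial of degree less than $\Lambda$ over a binary field of size at least $\Lambda T$. For a seed $z=(\alpha,\beta)$ of two field elements, let $h_z(m)$ be the first $\log T$ bits of $\beta\cdot m(\alpha)$. Distinct strings collide with probability at most $2/T$. Seeds have length $d=O(\log\Lambda+\log T)$, and we may lengthen them with dummy bits.

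Given $S\subseteq\Sigma^{d+\log T}$, the *strength* of $m$ is the fraction of seeds $z$ for which the concatenation $z\,h_z(m)$ lies in $S$.

**Lemma 2.3** *If $S$ has density $\sigma<1/16$, then at most $4\sigma T$ strings have strength at least $1/2$.*

**Proof**
Take $t\le T/4$ such strings. For each $z$, the number of elements of $S$ beginning with $z$ is at least the number of our strings that hash into $S$, minus the number of colliding pairs. Averaging over $z$ gives $\sigma T\ge t/2-t^2/T\ge t/4$. Thus $t\le4\sigma T<T/4$, which also rules out having $T/4$ or more such strings. □

Finally, we use two published theorems. The first concerns truth-table reducibility in the sense of computability theory.

**Theorem 2.4 ([7])** *A set that is truth-table reducible to $R_U$ for every universal prefix machine $U$ is decidable.*

The second provides probabilistically checkable proofs of proximity.

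**Theorem 2.5 ([4], see also [11])** *Let $Q$ be a set of pairs $(u,f)$ that is decidable in nondeterministic time $2^{|u|^{O(1)}}$, where $u$ determines the length $|f|\le2^{|u|^{O(1)}}$. Let $\delta>0$ be a constant. There is a probabilistic verifier, running in time polynomial in $|u|$, with nonadaptive access to $f$ and to a proof of length $2^{|u|^{O(1)}}$, such that:*

- *If $(u,f)\in Q$, some proof is always accepted.*
- *If no $f'$ with $(u,f')\in Q$ is within relative distance $\delta$ of $f$, every proof is accepted with probability at most $1/2$.*

# 3 Nonreducibility Results

This section shows that a suitable universal machine defeats all reductions from a set outside $\mathrm{AEXP}(\mathrm{poly})$.

**Theorem 3.1** *Let $A$ be decidable and not in $\mathrm{AEXP}(\mathrm{poly})$. There is a universal $U$ such that $A$ has no $r$-round reduction to $R_U$ for any constant $r$.*

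As in [3], we play a game against a standard universal machine for control of the reduction's answer. That game can last exponentially long. We use the gap between the acceptance probabilities to make it short.

## 3.1 Short Games

Let $M$ be a machine that, with any oracle, uses at most $r$ rounds and $q=q(|x|)$ steps on input $x$. Let $p_x(S)$ be its acceptance probability when the oracle is the complement of $S$.

**Lemma 3.2** *If $S_0\subseteq S_1\subseteq\cdots\subseteq S_k$, then $\sum_i|p_x(S_i)-p_x(S_{i-1})|\le(q+1)^r$.*

**Proof** (of Lemma 3.2)
Fix the coins. Let $c_j$ count the steps of the chain at which the answers in the first $j$ rounds change, so $c_0=0$. The changes in the first $j-1$ rounds cut the chain into $c_{j-1}+1$ intervals. Within an interval the $j$-th batch is fixed, and each of its queries changes its answer at most once. Hence $c_j+1\le(q+1)(c_{j-1}+1)$. The output changes at most $c_r<(q+1)^r$ times. Now average over the coins. (Lemma 3.2) □

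For a finite set $F$ and a dyadic rational $\delta>0$, define the game $G(M,x,F,\delta)$ as follows. The position is a set $S$, initially $F$. The players Yes and No alternate, and Yes starts. A move adds a possibly empty set of strings of length at most $q$ to $S$.

Yes must achieve $p_x(S)\ge3/5$ with each move, and No must achieve $p_x(S)\le2/5$. Each player may add a total weight of at most $\delta$. A player who cannot move loses.

**Observation 3.1** *For fixed $M$, $F$ and $\delta$, the set of inputs $x$ on which Yes wins is in $\mathrm{AEXP}(\mathrm{poly})$.*

Indeed, every move after the first changes $p_x$ by at least $1/5$. By Lemma 3.2 there are at most $5(q+1)^r+1$ moves. Each has exponential length, and its legality can be checked in exponential time.

## 3.2 Constructing the Machine

**Proof** (of Theorem 3.1)
Enumerate the machines $M_1,M_2,\ldots$, each with a polynomial clock $q_e$ and a constant bound on its rounds. By Observation 3.1, for all $e$, $F$ and $\delta$ there is an input $x$ on which the *wrong* player wins $G(M_e,x,F,\delta)$. That means Yes wins and $x\notin A$, or No wins and $x\in A$. Since $A$ is decidable, we can find such an $x$ effectively.

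Fix a universal $V$ and let $O=\{z\mid K_V(z)+5<|z|\}$. Then $\mu(O)\le2^{-6}$. We will enumerate a set $Y$ with $\mu(Y)\le1/4$. Define $U(0^5p)=V(p)$. On inputs beginning with 1, let $U$ run the Kraft–Chaitin machine for the requests $(|z|-2,z)$, $z\in Y$. Then $U$ is universal and $\overline R_U=O\cup Y$.

Let $S$ be the part of $O\cup Y$ enumerated so far. At each stage, games $1,\ldots,d$ are active for some $d\ge0$. Game $e$ has a budget $\delta_e$ and a length bound $\ell_e$, and we set $\ell_0=0$. The game is played in *runs*.

To start a run, we set $F=S$ and find an input $x_e$ on which the wrong player wins $G(M_e,x_e,F,\delta_e)$. We set $\ell_e=\max(\ell_{e-1},q_e(|x_e|))$ and take the winner's side. On our turn we follow a winning strategy and enumerate our move into $Y$. On the opponent's turn we wait until $p_{x_e}(S)$ meets his goal, which may happen at once. We then treat the newly arrived strings of length at most $q_e(|x_e|)$ as his move. Figure 1 describes the stages.

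> enumerate the next string $z$ of $O$
> **if** some active game $e$ has $|z|\le\ell_e$, **then** for the least such $e$:
>  discard all games with larger index
>  charge $z$ to the current run of game $e$
>  **if** the strings charged to this run weigh more than $\delta_e$
>   **then** start a new run of game $e$, with the same $\delta_e$
>   **else** continue the run
> let $d$ be the number of active games
> create game $d+1$ with $\delta_{d+1}=2^{-s-5-\ell_d}$ and start its first run

Figure 1: Stage $s\ge1$ of the construction of $Y$

We verify three properties.

1. *The games do not interfere.* Since $\delta_e<2^{-\ell_{e-1}}$, game $e$ never adds a string of length at most $\ell_{e-1}$. Games with smaller index act only before game $e$ is created or when it is discarded. So during a run of game $e$, each new string of length at most $\ell_e$ is either part of our move or charged to the run. The opponent therefore stays within his budget as long as the run lasts, and we can always reply.

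2. *The set $Y$ is light.* First runs add weight at most $\sum_{s\ge1}2^{-s-5}=2^{-5}$. Any other run adds at most $\delta_e$, which is less than the weight charged to the preceding run. Each string of $O$ is charged at most once. Thus $\mu(Y)\le2^{-5}+2^{-6}$.

3. *Every machine fails.* Suppose the games before $e$ have reached their final runs, and $O$ has been enumerated up to length $\ell_{e-1}$. From then on game $e$ is never discarded. Each restart uses up more than $\delta_e$ of the weight of $O$, so game $e$ also has a final run. That run ends with the opponent never meeting his goal again. Hence either $x_e\notin A$ and $p_{x_e}(\overline R_U)>2/5$, or $x_e\in A$ and $p_{x_e}(\overline R_U)<3/5$.

So no $M_e$ reduces $A$ to $R_U$. (Theorem 3.1) □

# 4 Reducibility Results

We now prove the converse, for each universal machine separately.

**Theorem 4.1** *For every universal $U$, $\mathrm{AEXP}(\mathrm{poly})\subseteq\mathrm{BPP}_{\mathrm{tt}}^{R_U}$.*

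We use the oracle as a board on which exponentially long messages can be posted. We post a message by making its hash values nonrandom. The machine $U$ may post messages too, and nothing tells its messages from ours. By Lemma 2.2, we can afford only a small fraction of all postings.

Section 4.1 constructs a referee that we can convince at this cost. Section 4.2 implements the board. Sections 4.3 and 4.4 show how a randomized nonadaptive machine learns the verdict.

## 4.1 Anonymous Games

A *game* of depth $N$ and width $w$ is a tree of depth at most $N$. Each inner node belongs to White or Black, and its children are named by strings in $\Sigma^w$. Each leaf is won by one of the players.

A *board* is a set of fewer than $T$ messages, for a parameter $T$. A *referee* maps each board to a verdict, White or Black. The verdict is *wrong* if it is not the player with a winning strategy. A *repair rule* names a new message for each board with a wrong verdict.

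In a sequence $m_1,\ldots,m_t$ of distinct messages, $m_i$ is a *repair* if the verdict on $\{m_1,\ldots,m_{i-1}\}$ is wrong and $m_i$ is the message named by the rule.

**Lemma 4.2** *For every $\varepsilon>0$ there is a constant $c$ with the following property. For each game of depth $N\ge1$ and width $w\ge1$, and each $T$, there are a set of messages of length $O(Nw+\log T)$, a referee and a repair rule such that every sequence of $t<T$ distinct messages contains at most*

$$\varepsilon t+(2N)^c$$

*repairs. Given an oracle for the owners of nodes and the winners of leaves, the referee runs in time polynomial in $N$, $w$ and $T$. All these objects are computable from $\varepsilon$, $T$ and the game.*

The idea is to gain a small constant factor and iterate. Each move of the game is carried out by a long contest under the previous referee. A player may take a move back, but only through a contest biased against that player. The loser must keep taking moves back, which saves the winner messages. The winner takes back only forged moves, and forging them has cost her nothing.

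**Proof** (of Lemma 4.2)
Give each inner node an extra child, its *forfeit*, which is a leaf lost by the node's owner. Let $P$ be the winner and $\overline P$ the loser. Fix a winning strategy $\sigma$ for $P$. A node is *good* if all moves of $P$ on the path to it follow $\sigma$, and *bad* otherwise. Good leaves are won by $P$. The paths to two incomparable good nodes separate at a node of $\overline P$.

Choose $D$ with $(59/60)^D\le\varepsilon$, and put

$$\lambda=240\cdot2^D,\qquad s_k=\bigl(\lambda^3(N+1)\bigr)^k.$$

Let $H_j=(5/4)^j$ if $P$ is White, and $H_j=(5/4)^{-j}$ if $P$ is Black. The lemma is the case $k=D$, $j=0$ of the next claim.

**Claim 4.1** *For $0\le k\le D$ and $|j|\le D-k$, there are a referee $\mathcal R_{k,j}$ and a repair rule that allow at most $(59/60)^kH_jt+s_k$ repairs among $t$ messages. The set of messages depends on $k$ but not on $j$.*

**Proof** (of Claim 4.1)
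For $k=0$, a message consists of a color and an index in $\{1,\ldots,T\}$. The verdict is White iff the number of white messages is at least $(5/4)^j$ times the number of black ones. A repair adds a message of the winner's color. There are at most $H_jt+1$ repairs.

For the step from $k$ to $k+1$, write $s=s_k$, $\theta=\lambda s$ and $b=\lambda\theta$.

*The board.* A message now consists of a *label* $g$ and a message of level $k$. Let $L_g$ be the board of level $k$ formed by the messages with label $g$. We call $g$ *full* if $|L_g|\ge b$.

An *attempt* is a pair $(v,i)$, where $v$ is an inner node and $1\le i\le T$. It has a *token* $(v,i,u)$ for each child $u$ of $v$. There are two kinds of labels:

- Each token $(v,i,u)$ with $u$ not the forfeit is a *work label* of the attempt.
- Each token $\tau$ has two *cancel labels* $(\tau,Q)$, one for each player $Q$.

A token that is a work label *exists* if that label is full. The forfeit token exists if the attempt contains at least $b$ messages outside its largest work label. An attempt is *finished* if one of its tokens exists. An unfinished attempt contains fewer than $2b$ messages.

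An existing token is *cancelled* if one of its cancel labels is full, and *live* otherwise. Existing, being finished and being cancelled all persist as the board grows. A node $u$ is *live* if some token $(v,i,u)$ is live.

Each label $g$ is *held* by one player:

- A label $(\tau,\text{White})$ is held by $\mathcal R_{k,j+1}(L_g)$.
- A label $(\tau,\text{Black})$ is held by $\mathcal R_{k,j-1}(L_g)$.
- A work label at $v$ is held by $\mathcal R_{k,j}(L_g)$ if $|L_g|\ge\theta$. Otherwise it is held by the opponent of the owner of $v$.

Figure 2 defines the referee. It does not depend on $P$ or $\sigma$.

> 1. **if** White holds $(\tau,\text{White})$ for some live $\tau$, **return** White
> 2. **if** Black holds $(\tau,\text{Black})$ for some live $\tau$, **return** Black
> 3. **if** two live nodes are incomparable, take the first such pair and **return** the opponent of the owner of their last common ancestor
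> 4. let $v$ be the deepest live node, or the root if there is none
>  **if** $v$ is a leaf, **return** its winner
>  let $(v,i)$ be the first unfinished attempt at $v$
>  **if** the owner of $v$ holds a work label of $(v,i)$, **return** the owner
>  **else return** the other player

Figure 2: The referee $\mathcal R_{k+1,j}$

*The repair rule.* Suppose the verdict is $\overline P$. To *contest* a label means to add the message that the rule of level $k$ names for it. Use the first case that applies.

(a) If $\overline P$ holds $(\tau,\overline P)$ for a live $\tau$, contest that label.

(b) If the node of some live token $\tau$ is bad, contest $(\tau,P)$. The winner does not hold this label, since otherwise line 1 or 2 would give her the verdict.

(c) Otherwise all live nodes are good. The verdict must then come from an attempt $(v,i)$ in line 4, with $v$ good. If $\overline P$ owns $v$, he holds a work label of the attempt, and we contest it. If $P$ owns $v$, consider $g=(v,i,\sigma(v))$. Contest $g$ if $|L_g|\ge\theta$. If $|L_g|<\theta$, add any new message under $g$, which we call a *filler*.

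*Counting the repairs.* Fix a sequence of $t$ messages. A label is *used* if a repair occurs under it, and an attempt is used if one of its work labels is.

Under a used cancel label, we *count* the first $b$ messages, or all of them if there are fewer. Under a used work label, we count the messages that arrive while its attempt is unfinished. In both cases the counted messages form an initial segment of the label's messages, and they include all its repairs.

Let $W$, $X$ and $Y$ be the numbers of counted messages under work labels, labels $(\tau,P)$ and labels $(\tau,\overline P)$, respectively. Let $Z=t-W-X-Y$. Let $C$ be the number of tokens cancelled by the end. Each of them has a full cancel label, so

$$bC\le X+Y+Z. \tag{1}$$

Next we show that

$$X\le2Z. \tag{2}$$

Suppose $(\tau,P)$ is used. Then $\tau=(v,i,u)$ exists and $u$ is bad. If $v$ is bad, no work label of $(v,i)$ is used. If $v$ is good, then $P$ owns $v$, $u\ne\sigma(v)$, and only $(v,i,\sigma(v))$ can be used. In either case, the existence of $\tau$ provides $b$ messages under unused work labels of $(v,i)$. A message serves at most two tokens in this way: its own label and the forfeit. This proves (2).

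We also claim that

$$\text{at most } 2C+N+1 \text{ attempts are used.} \tag{3}$$

When a repair occurs in $(v,i)$, all earlier attempts at $v$ are finished and no child of $v$ is live. So each of those attempts has a cancelled token. Apart from the last used attempt at each node, there are therefore at most $C$ used attempts.

To count the nodes, consider the last repair under a work label. The live nodes then form a chain. Any node other than the root that has a used attempt has been live by that time. It either lies on the chain or has a cancelled token. There are thus at most $C+N+1$ such nodes, including the root, which proves (3).

Each used attempt contributes at most $2b$ to $W$. By (1), (2) and (3),

$$t\le5(X+Y+Z)+2b(N+1)\le30\Bigl(\frac Z2+\frac Y5\Bigr)+2b(N+1).$$

Using (2) again,

$$W+\frac54X+\frac45Y\ \le\ t-\frac Z2-\frac Y5\ \le\ \frac{29}{30}t+\frac{b(N+1)}{15}. \tag{4}$$

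Put $\rho=(59/60)^kH_j$, and note that $2^{-D}\le\rho\le\lambda$. Apply the induction hypothesis to the counted messages of each contested label. The rates are $\rho$ for work labels, $\frac54\rho$ for labels $(\tau,P)$, and $\frac45\rho$ for labels $(\tau,\overline P)$. So the number of repairs is at most $\rho$ times (4), plus $s$ for each contested label, plus the number of fillers.

A contested work label has at least $\theta$ messages, so there are at most $t/\theta$ of them. At most $2t/b$ tokens exist, so at most $4t/b$ cancel labels are contested. By (3) and $C\le t/b$, there are at most $\theta(2t/b+N+1)$ fillers. These additional terms total at most

$$\frac t\lambda+\frac{4t}{\lambda^2}+\frac{2t}\lambda+\theta(N+1)\ \le\ \frac{\rho t}{60}+\theta(N+1).$$

Altogether there are at most

$$\frac{59}{60}\rho t+\Bigl(\frac{\rho b}{15}+\theta\Bigr)(N+1)\ \le\ \frac{59}{60}\rho t+s_{k+1}$$

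repairs. (Claim 4.1) □

A message of level $D$ consists of $D$ labels and a message of level 0, which gives the length bound. The referee examines only nonempty labels and the cancel labels of existing tokens, and its recursion has constant depth. So it runs in polynomial time. (Lemma 4.2) □

One board can handle all inputs of a given length. Let $\chi_n\in\Sigma^{2^n}$ be the characteristic string of $A$ on $\Sigma^n$. A *judge* is like a referee, except that it outputs a string in $\Sigma^{2^n}$ or nothing. It is wrong unless it outputs $\chi_n$.

**Corollary 4.3** *Let $A\in\mathrm{AEXP}(\mathrm{poly})$ and $\varepsilon>0$. There is a polynomial $s$ such that for all $n$ and $T$ there are a set of messages, a judge and a repair rule that allow at most $\varepsilon t+s(n)$ repairs among $t<T$ messages. The message length and the judge's running time are at most $2^{n^{O(1)}}T^{O(1)}$. All these objects, including $s$, are computable uniformly in $\varepsilon$, $n$ and $T$.*

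**Proof** (of Corollary 4.3)
For $\chi\in\Sigma^{2^n}$, define a game $G_\chi$. Black chooses $x\in\Sigma^n$. The players then play the game that defines $A$ on $x$, with White defending the answer $\chi(x)$. White wins $G_\chi$ iff $\chi=\chi_n$.

Apply Lemma 4.2 with $\varepsilon/2$ to each $G_\chi$, and let $s'$ be the additive term, which is polynomial in $n$. A message now consists of a claim $\chi$ and a message for $G_\chi$. A claim is *open* if it has at least $\theta=\lceil2s'/\varepsilon\rceil$ messages. The judge outputs the first open claim whose referee says White.

If $\chi_n$ is not open, a repair adds any new message under it. If $\chi_n$ is open and the judge is wrong, the referee of some open claim is wrong, and we use the repair rule of that claim. At most $t/\theta$ claims are open. So there are at most $\theta+\varepsilon t/2+s't/\theta\le\varepsilon t+\theta$ repairs. (Corollary 4.3) □

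## 4.2 Coding into the Oracle

We define the board as the set of messages of high strength. A reduction can only estimate strengths, so messages just below the threshold pose a problem. We push all such messages onto the board, which costs little.

**Lemma 4.4** *Let $A\in\mathrm{AEXP}(\mathrm{poly})$ and let $U$ be universal. There are a rational constant $\eta>0$ and polynomially bounded, efficiently computable $T=T(n)$ and $d=d(n)$ with the following property. Take the messages and judge of Corollary 4.3 for $\varepsilon=\eta$. Measure strengths with respect to $\overline R_U\cap\Sigma^{d+\log T}$, and let $L_n$ be the set of messages of strength at least $3/4$. For all large $n$:*

1. *$|L_n|<T$, and the judge outputs $\chi_n$ on $L_n$.*
2. *No message has strength in $[3/4-4\eta,\,3/4)$.*
3. *$K(L_n)=O(\log n)$.*

**Proof** (of Lemma 4.4)
For each $e\ge1$ we enumerate a set $Y_e$. Put $\eta=4^{-e}/48$, and let $s$ be the polynomial of Corollary 4.3 for $\varepsilon=\eta$. Let $T(n)$ be the least power of two that is at least $8\cdot4^e(n+1)^2(s(n)+1)$. Choose the seed length $d(n)$ so that $2^{-d}\le\eta$ and $\ell_n=d+\log T$ is strictly increasing in $n$.

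For all $n$ in parallel, run the process of Figure 3. It maintains a set $S\subseteq\Sigma^{\ell_n}$, initially empty. Strengths refer to $S$, and $L$ is the set of messages of strength at least $3/4$. By Lemma 2.3, $|L|<T$ whenever the judge is consulted.

> **while** $S$ has density less than $1/16$
>  **if** some message $m$ has strength in $[3/4-4\eta,\,3/4)$
>   **then** add to $S$ and $Y_e$ the fewest strings $z\,h_z(m)$ that put $m$ in $L$
>  **else if** the judge is wrong on $L$
>   **then** add to $S$ and $Y_e$ all strings $z\,h_z(m)$, where $m$ is the repair
>  **else** wait for the next element of $\overline R_U\cap\Sigma^{\ell_n}$ and add it to $S$

Figure 3: The coding process for inputs of length $n$

Let $\sigma_n$ be the density of $\overline R_U$ at length $\ell_n$, and let $y_n$ be the weight that this process adds to $Y_e$. Consider the moment just before its last addition to $Y_e$. The density of $S$ is then below $1/16$ and at most $\sigma_n+y_n$. So the board has $t\le4(\sigma_n+y_n)T$ messages.

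List these messages in order of entry. When several enter together, put the message $m$ of Figure 3 first, if there is one. The first branch has been taken at most $t$ times, each time adding weight at most $5\eta/T$. Each use of the second branch is a repair in our list. It has therefore been taken at most $\eta t+s(n)$ times, each time adding weight at most $1/T$. Including the last addition,

$$y_n\le\frac{6\eta t+s(n)+1}T\le24\eta(\sigma_n+y_n)+\frac{s(n)+1}T.$$

Hence $y_n\le48\eta\sigma_n+2(s(n)+1)/T$. The lengths $\ell_n$ are distinct, so $\sum_n\sigma_n\le1/2$. By the choice of $\eta$ and $T$, we get $\mu(Y_e)\le4^{-e}$.

By Lemma 2.2 we can fix $e$ with $Y_e\subseteq\overline R_U$. Then $S\subseteq\overline R_U$ at all times. Since $\sigma_n\to0$, the process never leaves its loop when $n$ is large. It ends up waiting forever with $S=\overline R_U\cap\Sigma^{\ell_n}$, which gives properties 1 and 2.

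For property 3, we recover $L_n$ from $n$ and $|L_n|$ by running the process until the board reaches that size. (Lemma 4.4) □

## 4.3 Reading Simple Tables

Hirahara [9] showed how to use the random strings to list-decode objects of logarithmic complexity. We need a nonadaptive form of this technique and include a proof. We begin with short strings.

**Lemma 4.5** *For every constant $c$ there is a probabilistic polynomial-time algorithm* List *with nonadaptive access to $R_U$ and the following property. For large $m$ and uniformly random $y\in\Sigma^m$, with probability at least $1-m^{-c}$ the output $\mathrm{List}(y)$ contains every $v\in\Sigma^m$ with $K(v\mid y)\le c\log m$.*

**Proof** (of Lemma 4.5)
We may assume that $c$ is an integer. Let $T$ be the least power of two that is at least $m^{c'}$, for a constant $c'$ chosen below. Hash the strings of length at most $m$, suitably padded, with seeds of length $O(\log m)$.

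Choose $i$ at random from a range of at least $16m^c$ and at most $32m^c$ lengths, starting at 1. Choose a random $\pi\in\Sigma^i$. Query $y\pi za$ for all seeds $z$ and all $a\in\Sigma^{\log T}$, and let

$$S=\{za\mid y\pi za\notin R_U\}.$$

The densities of $\overline R_U$ at different lengths sum to at most $1/2$. So the expected density of $S$ is at most $1/(32m^c)$. With probability at least $1-m^{-c}$ it is below $1/16$, and then fewer than $T$ strings have strength 1.

List all $v\in\Sigma^m$ whose prefixes all have strength 1, extending them one bit at a time. Give up if more than $T$ strings survive at some length.

Suppose $K(v\mid y)\le c\log m$, and let $v'$ be a prefix of $v$. For each seed $z$, we can describe $y\pi z\,h_z(v')$ by $m$, $i$, $|v'|$, the bits of $y\pi z$, and a program for $v$ given $y$. This takes $|y\pi z|+c''\log m+O(1)$ bits, where $c''$ depends only on $c$. Choose $c'>c''$. For large $m$ all these strings are nonrandom, so $v$ is listed. (Lemma 4.5) □

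We pass to exponentially long tables by decoding along lines, as in Sudan, Trevisan and Vadhan [15].

**Lemma 4.6** *For every constant $c$ there is a probabilistic polynomial-time algorithm that, on input $1^k$ and without queries, outputs a list of deterministic polynomial-time procedures with nonadaptive access to $R_U$. For large $k$ and every $W:\Sigma^k\to\Sigma$ with $K(W)\le c\log k$, with probability at least $0.99$ one of the procedures computes $W$.*

**Proof** (of Lemma 4.6)
Let $\mathbb F$ be the field of size $2^k$ and $F:\mathbb F^k\to\mathbb F$ the multilinear extension of $W$. For $y,u\in\mathbb F^k$, let $F_{y,u}(t)=F(y+tu)$, a polynomial of degree at most $k$. We encode both $(y,u)$ and $F_{y,u}$ by $m=2k^2$ bits. We have $K(F_{y,u}\mid y,u)=O(\log m)$. By Lemma 4.5 with a suitable constant, $F_{y,u}\in\mathrm{List}(y,u)$ with probability at least $1-m^{-2}$ for random $(y,u)$.

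Choose random $z,u_0\in\mathbb F^k$. We output one procedure for each position in $\mathrm{List}(z,u_0)$. It takes the constant term $a$ of the polynomial in that position as its guess for $F(z)$. With probability at least $1-m^{-2}$, some procedure guesses correctly. Consider that procedure.

To *decode* at a point $y$, choose $\tau$ at random from a fixed set of $2^{k-1}$ nonzero field elements, and put $u=(z-y)/\tau$. Find the first polynomial $f$ in $\mathrm{List}(y,u)$ with $f(\tau)=a$, and return $f(0)$.

For random $y$ and $z$, the pair $(y,u)$ is uniform and independent of $\tau$. A wrong polynomial agrees with $F_{y,u}$ at $\tau$ with probability at most $k/2^{k-1}$. So decoding fails with probability at most $k^{-2}$. By Markov's inequality, for all but a $1/200$ fraction of the points $z$, it fails with probability at most $200/k^2$ at a random $y$.

To compute $W(x)$, choose a random direction $u'$. Decode at $x+tu'$ for $k+1$ fixed nonzero values of $t$, and interpolate. Each of these points is uniform, so the error is at most $200(k+1)/k^2\le1/3$. The majority of $O(k)$ trials has error at most $4^{-k}$.

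Draw all coins in advance and make them part of the procedure. With probability at least $1-2^{-k}$ they work for every $x$. The three failure probabilities sum to less than $0.01$. The inputs to List depend only on $x$ and the coins, so all queries are nonadaptive. (Lemma 4.6) □

## 4.4 The Reduction

The final board has small complexity, and so does a proof of the judge's output on it. The reduction obtains a list of candidates for this data, checks them against the oracle, and trusts the largest board that passes.

**Proof** (of Theorem 4.1)
Let $A\in\mathrm{AEXP}(\mathrm{poly})$, and take $\eta$, $T$, $d$ and $L_n$ from Lemma 4.4. Fix a linear code Enc of polynomial length and constant relative distance $\gamma$, computable in polynomial time.

The *fingerprint table* of messages $m_1,\ldots,m_t$ has one block for each seed $z\in\Sigma^d$, namely

$$\mathrm{Enc}\bigl(h_z(m_1),\ldots,h_z(m_t)\bigr).$$

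Let $Q$ consist of the pairs $((1^n,t,x,b),f)$ such that $f$ is the fingerprint table of $t<T$ distinct messages on which the judge outputs a string $\chi$ with $\chi(x)=b$. This set is in nondeterministic exponential time. Apply Theorem 2.5 to it with $\delta=\gamma\eta$.

Let $W_n$ be the table that contains, in fixed slots, the following data:

- the fingerprint table of $L_n$, with the messages in lexicographic order;
- for each $x\in\Sigma^n$, the first proof that is always accepted for $(1^n,|L_n|,x,\chi_n(x))$ and that fingerprint table.

We view $W_n$ as a function on $\Sigma^k$ with $n\le k\le n^{O(1)}$. It is computable from $n$ and $L_n$, so $K(W_n)=O(\log k)$. Figure 4 gives the reduction.

> generate the procedures of Lemma 4.6
> **for** each procedure $g$, each $1\le t<T$ and each $b\in\Sigma$:
>  read the table $f$ and the proof for $x$ through $g$, as needed
>  run the verifier $n$ times on $(1^n,t,x,b)$
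>  sample $\lceil n/\eta^2\rceil$ seeds $z$
>  say $z$ *supports* $i$ if block $z$ of $f$ is a codeword $\mathrm{Enc}(a_1,\ldots,a_t)$ and $za_i\notin R_U$
>  let $(g,t,b)$ *pass* if all runs accept and each $i\le t$ is supported by at least a $3/4-\eta$ fraction of the samples
> **output** $b$ from a passing triple with the largest $t$, or 0 if none passes

Figure 4: The reduction on an input $x$ of length $n$

For each sampled $z$ we query $za$ for all $T$ values of $a$. The verifier and the procedures are nonadaptive, so every query is determined by $x$ and the coins. The running time is polynomial.

Fix the coins of Lemma 4.6, so that each procedure computes a fixed function. With probability at least $0.99$, one of them computes $W_n$. By Hoeffding's inequality, that procedure passes with $t=|L_n|$ and $b=\chi_n(x)$, except with exponentially small probability.

Now consider any triple $(g,t,b)$. If its table $f$ is not within distance $\delta$ of a table that is valid for $(1^n,t,x,b)$, it passes with probability at most $2^{-n}$. Otherwise, let $m_1,\ldots,m_t$ be the messages of such a valid table. At most a $\delta/\gamma=\eta$ fraction of the blocks of $f$ are codewords different from the corresponding blocks of that table.

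If some $m_i$ is not in $L_n$, its strength is below $3/4-4\eta$ by Lemma 4.4. Then fewer than a $3/4-3\eta$ fraction of all seeds support $i$, and the triple passes with exponentially small probability.

There are polynomially many triples. So, except with exponentially small probability, each passing triple corresponds to a subset of $L_n$ of size $t$ on which the judge gives $x$ the value $b$. The largest passing $t$ is then $|L_n|$, the subset is $L_n$ itself, and $b=\chi_n(x)$.

The reduction is thus correct with probability at least $2/3$ for all large $n$. We hardwire the remaining inputs. (Theorem 4.1) □

# 5 Characterization Results

The two bounds match.

**Theorem 5.1** *For any set $A$, the following are equivalent:*

1. *$A\in\mathrm{AEXP}(\mathrm{poly})$.*
2. *$A\in\mathrm{BPP}_{\mathrm{tt}}^{R_U}$ for every universal $U$.*
3. *For every universal $U$ there is a constant $r$ such that $A$ has an $r$-round reduction to $R_U$.*

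*In particular,*

$$\bigcap_U\mathrm{BPP}_{\mathrm{tt}}^{R_U}=\mathrm{AEXP}(\mathrm{poly}).$$

**Proof**
Theorem 4.1 shows that 1 implies 2, and 2 trivially implies 3. Assume 3. Taking the majority over all coin sequences turns each reduction into a truth-table reduction in the sense of computability theory. So $A$ is decidable by Theorem 2.4, and Theorem 3.1 gives 1. □

The class contains the whole exponential-time hierarchy. By Berman's theorem [5] and padding, the first-order theory of the reals with addition is complete for it under polynomial-time many-one reductions.

The theorem also shows how much randomness contributes. The corresponding class for deterministic nonadaptive reductions lies in PSPACE [3, 7]. Randomness therefore adds power unless $\mathrm{AEXP}(\mathrm{poly})=\mathrm{PSPACE}$. Once randomness is available, a constant number of further rounds adds nothing.

# 6 Conclusion

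We have identified the sets that reduce to the random strings by randomized nonadaptive reductions for every universal prefix machine. The same quantity drives both bounds: the number of times the reduction's answer can be overturned as the oracle changes. It is at most polynomial, and polynomially many changes suffice to play a game of polynomial depth.

For a growing number $r(n)$ of rounds, Lemma 3.2 limits the game of Section 3 to $n^{O(r(n))}$ moves. It would be interesting to match this bound for slowly growing $r$.

The exponent in the running time of our reduction depends on $U$, through the constant $\varepsilon$ in Lemma 4.2. We do not know whether a single polynomial time bound can serve all universal machines for a given set in $\mathrm{AEXP}(\mathrm{poly})$.

# References

[1] E. Allender, H. Buhrman, and M. Koucký. What can be efficiently reduced to the Kolmogorov-random strings? *Annals of Pure and Applied Logic*, 138:2–19, 2006.

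[2] E. Allender, H. Buhrman, M. Koucký, D. van Melkebeek, and D. Ronneburger. Power from random strings. *SIAM Journal on Computing*, 35(6), 2006.

[3] E. Allender, L. Friedman, and W. Gasarch. Limits on the computational power of random strings. *Information and Computation*, 222:80–92, 2013.

[4] E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, and S. Vadhan. Short PCPs verifiable in polylogarithmic time. In *Proc. CCC*, pages 120–134, 2005.

[5] L. Berman. The complexity of logical theories. *Theoretical Computer Science*, 11, 1980.

[6] H. Buhrman, L. Fortnow, D. van Melkebeek, and L. Torenvliet. Separating complexity classes using autoreducibility. *SIAM Journal on Computing*, 29(5), 2000.

[7] M. Cai, R. Downey, R. Epstein, S. Lempp, and J. Miller. Random strings and truth-table degrees of Turing complete c.e. sets. *Logical Methods in Computer Science*, 10(3:15), 2014.

[8] R. Downey and D. Hirschfeldt. *Algorithmic Randomness and Complexity*. Springer, 2010.

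[9] S. Hirahara. Unexpected hardness results for Kolmogorov complexity under uniform reductions. In *Proc. STOC*, 2020.

[10] S. Hirahara. Unexpected power of random strings. In *Proc. ITCS*, 2020.

[11] T. Mie. Short PCPPs verifiable in polylogarithmic time with O(1) queries. *Annals of Mathematics and Artificial Intelligence*, 56, 2009.

[12] A. Milovanov. Limit on the computational power of C-random strings. arXiv:2605.16261, 2026.

[13] An. Muchnik and S. Positselsky. Kolmogorov entropy in the context of computability theory. *Theoretical Computer Science*, 271, 2002.

[14] M. Saks and R. Santhanam. On randomized reductions to the random strings. In *Proc. CCC*, pages 29:1–29:30, 2022.

[15] M. Sudan, L. Trevisan, and S. Vadhan. Pseudorandom generators without the XOR lemma. *Journal of Computer and System Sciences*, 62(2), 2001.
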